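# The Brown–Shields criterion holds after a change of variable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brown and Shields conjectured that an outer function $f$ in the Dirichlet space is cyclic if its radial zero set has capacity zero. This was recently disproved. We show that the statement becomes true, in the Dirichlet space and in all the standard weighted Dirichlet spaces, once the circle is reparametrized by the measure $(1+\log^-|f|)\,d\theta$. It follows that the original conjecture holds whenever $\log|f|\in L^p$ for some $p>1$. We determine exactly which growth restrictions on $1/f$ make the conjecture true. In the weighted spaces it fails however slowly $1/f$ grows. We apply these results to the spectra of model operators.

## 1. Introduction

For $0<\alpha\le1$, let $\mathcal D_\alpha$ be the space of analytic functions $f=\sum a_nz^n$ on the disc $\mathbb D$ with $\|f\|^2=\sum(n+1)^\alpha|a_n|^2<\infty$. The Dirichlet space is $\mathcal D=\mathcal D_1$. Let $[f]$ be the closure of the polynomial multiples of $f$. The function $f$ is *cyclic* if $[f]=\mathcal D_\alpha$. Its radial zero set is
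$$Z(f)=\{\zeta\in\mathbb T:\lim_{r\to1}f(r\zeta)=0\}.$$
Put $K(t)=t^{\alpha-1}$ if $\alpha<1$, and $K(t)=\log(4/t)$ if $\alpha=1$. We write $\operatorname{cap}$ for the outer capacity on $\mathbb T$ given by the kernel $K(|\zeta-\xi|)$. Sets of capacity zero are called *polar*.

Clouâtre and Timko [CT] ask how far the spectrum of an operator annihilated by an ideal of multipliers can be read from the vanishing of that ideal, especially on the boundary. For a class of spaces containing $\mathcal D_\alpha$, they identify the spectrum of the model operator with an algebraically defined set, the *support* of the ideal. If the ideal is generated by one multiplier $f$, its support is empty exactly when $f$ is cyclic. So computing the support includes the classical problem of recognizing cyclic vectors.

### Previous results

A cyclic function is outer and has polar zero set. Brown and Shields [BS, Question 12] conjectured the converse in $\mathcal D$. Write
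$$\underline Z(f)=\{\zeta\in\mathbb T:\liminf_{z\to\zeta}|f(z)|=0\}\supset Z(f).$$
An outer $f\in\mathcal D$ is known to be cyclic in the following cases.

- $\underline Z(f)$ is countable (Hedenmalm–Shields [HS], Richter–Sundberg [RS2]).
- The $t$-neighbourhoods $E_t$ of $E=\underline Z(f)$ have capacity tending to zero fast enough (El-Fallah–Kellay–Ransford [EKR1]).
- $|E_t|=O(t^\mu)$ for some $\mu>0$, and $\int_0dt/|E_t|=\infty$ [EKR2]. This proves the conjecture for continuous functions whose zero set is a generalized Cantor set. The weighted version is in [EKR3].
- $|f|\le1$ and an iterated logarithm of $1/f$ is a quotient of multipliers with cyclic denominator (Aleman–Richter [AR]).

In November 2026, Chen, Fang and Guo [CFG] disproved the conjecture in $\mathcal D$. Malman [M] then found a polar Carleson set such that no Hölder continuous function in $\mathcal D$ vanishing on it is cyclic. These results leave open what should replace the conjecture, and for which functions it is true.

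### New results

Integrals over $\mathbb T$ and lengths $|I|$ refer to normalized arc length. For an outer function $f$, put
$$w=w_f=1+\log^-|f|,\qquad \Lambda=\int_{\mathbb T}w .$$
Let $\Phi=\Phi_f$ be the orientation-preserving homeomorphism of $\mathbb T$ that fixes $1$ and satisfies
$$|\Phi(I)|=\frac1\Lambda\int_Iw\qquad\text{for every arc }I .$$
Then $\Phi$ is absolutely continuous and $\Phi^{-1}$ is Lipschitz.

**Theorem A.** *Let $0<\alpha\le1$ and let $f\in\mathcal D_\alpha$ be outer. If $\Phi_f(Z(f))$ is polar, then $f$ is cyclic.*

Thus, for every outer $f\in\mathcal D_\alpha$,
$$\Phi_f(Z(f))\text{ polar}\ \Longrightarrow\ f\text{ cyclic}\ \Longrightarrow\ Z(f)\text{ polar}.$$
We do not claim that the first implication reverses, so this is not a description of all cyclic vectors. But the three conditions coincide whenever $\Phi_f$ preserves polar sets. This proves the conjecture for a large class of functions, with no assumption of continuity and no assumption on the shape of the zero set.

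**Theorem B.** *Let $f\in\mathcal D$ be outer. Suppose that $\log|f|\in L^p(\mathbb T)$ for some $p>1$, or more generally that*
$$|f(z)|\ge\exp\big(-C(1-|z|)^{-\gamma}\big)\quad\text{for some }\gamma<1. \tag{1.1}$$
*Then $f$ is cyclic if and only if $Z(f)$ has logarithmic capacity zero.*

The hypothesis (1.1) is the exact threshold. Call $\rho$ a *modulus* if it is continuous, increasing and concave on $[0,1]$, with $\rho(0)=0$. Every outer function satisfies, for some modulus $\rho$,
$$\log\frac1{|f(z)|}\le C\,\frac{\rho(1-|z|)}{1-|z|}\qquad(z\in\mathbb D). \tag{1.2}$$

**Theorem C.** *Let $0<\alpha\le1$ and let $\rho$ be a modulus. The following are equivalent.*

1. *Every outer $f\in\mathcal D_\alpha$ that satisfies (1.2) and has polar zero set is cyclic.*
2. *Either $\alpha=1$ and $\rho(t)=O(t^\beta)$ for some $\beta>0$, or $\alpha<1$ and $\rho(t)=O(t)$.*

*When (2) fails, there is a counterexample that is continuous on $\overline{\mathbb D}$.*

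In particular, the weighted Brown–Shields conjecture is false for every $\alpha\in(0,1)$, even if $1/f$ grows arbitrarily slowly.

**Corollary D.** *(a) An outer $f\in\mathcal D_\alpha$ with countable radial zero set is cyclic.*

*(b) Let $f\in\mathcal D$ be outer and let $E\supset\underline Z(f)$ be a nonempty closed polar set. If $\log\operatorname{dist}(\cdot,E)\in L^p$ for some $p>1$, then $f$ is cyclic.*

Part (b) weakens the first hypothesis of [EKR2] and replaces the second by polarity alone.

Finally we return to spectra. The support of an ideal $\mathfrak a$ of multipliers is the set of $\lambda$ with $1\notin\mathfrak a+(z-\lambda)\operatorname{Mult}(\mathcal D_\alpha)$. For $X\subset\mathbb T$, let $X^\sharp$ be the set of points all of whose neighbourhoods meet $X$ in a non-polar set.

**Corollary E.** *Let $f$ be an outer multiplier of $\mathcal D_\alpha$, let $\mathfrak a$ be the weak-$*$ closed ideal it generates, and let $T$ be the compression of $M_z$ to $\mathcal D_\alpha\ominus[f]$. Then*
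$$Z(f)^\sharp\subset\sigma(T)=\operatorname{supp}\mathfrak a\subset\Phi_f^{-1}\big(\Phi_f(Z(f))^\sharp\big).$$
*If $\alpha=1$ and (1.1) holds, then $\sigma(T)=Z(f)^\sharp$.*

**Method.** To approximate $1$ from within $[f]$, we retain $|f|$ near the zero set and use a cut-off function elsewhere. Such gluing goes back to Korenblum; compare the fusion lemma of [EKR2]. The cost of the gluing is linear in the measure $w\,d\theta$. In the coordinate $\Phi$ this measure is arc length, and a Hardy inequality bounds the cost by a capacity. We therefore design the cut-off on the dyadic tree of the new coordinate, pull it back, and only then make it analytic.

## 2. The modulus of an outer function

Implied constants may depend on $\alpha$, and outside Section 5 also on $f$. For $h=\sum a_nz^n$ put
$$D(h)=\sum n^\alpha|a_n|^2\asymp\int_{\mathbb D}|h'|^2(1-|z|)^{1-\alpha}\,dA .$$
We use the following standard facts. General references are [AH] and [EKMR].

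**(F1)** Capacity is countably subadditive, and an arc of length $\ell$ has capacity $\lesssim1/K(\ell)$. Lipschitz maps preserve polar sets, and so do Hölder maps when $\alpha=1$. For every open $G\subset\mathbb T$ there is a positive measure on $\mathbb T$, of energy at most $\operatorname{cap}G$, whose potential is at least $1$ a.e. on $G$.

**(F2)** Suppose $u\in L^2(\mathbb T)$ and $\iint|u(\zeta)-u(\xi)|^2|\zeta-\xi|^{-1-\alpha}<\infty$. Then the averages of $u$ over shrinking arcs centred at $\zeta$ converge uniformly for $\zeta$ outside an open set of arbitrarily small capacity [AH, Theorem 6.2.1].

**(F3)** If $f,g\in\mathcal D_\alpha$ and $|g|\le C|f|$ on $\mathbb D$, then $g\in[f]$ ([RS1, Corollary 5.5], [A2, Corollary IV.4.4]). Every member of $[f]$ has radial limit zero on $Z(f)$ outside a polar set.

**(F4)** For $\alpha=1$ and $f$ outer, Carleson's formula [C2] states that
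$$D(f)=\iint\frac{(|f(\zeta)|^2-|f(\xi)|^2)(\log|f(\zeta)|-\log|f(\xi)|)}{|\zeta-\xi|^2}\,d\zeta\,d\xi .$$

Write $P(z,\zeta)$ for the Poisson kernel and $P_z[\,\cdot\,]$ for the Poisson integral. Following Aleman [A1], we work with
$$\Gamma_z(h)=P_z[|h|^2]-|h(z)|^2,\qquad \Gamma(h,r)=\int_{\mathbb T}\Gamma_{r\tau}(h)\,d\tau=\sum(1-r^{2n})|a_n|^2 .$$
Comparing coefficients gives
$$D(h)\asymp\int_0^1\frac{\Gamma(h,r)}{(1-r)^{1+\alpha}}\,dr\quad(\alpha<1),\qquad D(h)=\lim_{r\to1}\frac{\Gamma(h,r)}{1-r^2}\quad(\alpha=1). \tag{2.1}$$

For $s,c>0$ let
$$B(s,c)=s^2-c^2-2c^2\log(s/c).$$
Then $B(s,c)\ge(s-c)^2$, and $B(s,c)\le s^2$ when $c\le s$. Differentiation shows that $B$ increases when either argument moves away from the other. Hence, with $\wedge$ denoting the minimum,
$$B(s\wedge s',c\wedge c')\le B(s,c)+B(s',c'). \tag{2.2}$$
For outer $h\in H^2$, minimizing in $c$ gives
$$\Gamma_z(h)=P_z\big[B(|h|,|h(z)|)\big]=\min_{c>0}P_z\big[B(|h|,c)\big]. \tag{2.3}$$
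Removing an inner factor decreases $\Gamma_z$. So (2.1)–(2.3) show that, for nonzero $h\in\mathcal D_\alpha$, the outer function $h\wedge1$ with boundary modulus $|h|\wedge1$ satisfies
$$D(h\wedge1)\lesssim D(h). \tag{2.4}$$

Until the end of Section 4, $f\in\mathcal D_\alpha$ is a fixed outer function.

**Lemma 1 (gluing).** *Let $H\in\mathcal D_\alpha$ be outer with $|H|\le1$, and let $U\subset\mathbb T$ be measurable. Let $g$ be outer, with $|g|=|H|\wedge|f|$ on $U$ and $|g|=|H|$ off $U$. Then*
$$D(g)\lesssim D(H)+D(f)+S(H,U),\qquad S(H,U):=\int_Uw(\xi)\int_{\mathbb T\setminus U}\frac{|H(\zeta)|^2}{|\zeta-\xi|^{1+\alpha}}\,d\zeta\,d\xi .$$

*Proof.* Fix $z\in\mathbb D$. Put $a=|H(z)|$, $X=P_z[|H|^21_{\mathbb T\setminus U}]$ and $Y=P_z[w1_U]$. We claim that
$$\Gamma_z(g)\le5\Gamma_z(H)+\Gamma_z(f)+8XY. \tag{2.5}$$

Suppose $Y\ge1/2$, and let $c=a\wedge|f(z)|$. On $U$ we have $B(|g|,c)\le B(|H|,a)+B(|f|,|f(z)|)$ by (2.2). Off $U$ we have $B(|g|,c)\le|H|^2$ where $c\le|H|$, and $B(|g|,c)\le B(|H|,a)$ where $c>|H|$. By (2.3), $\Gamma_z(g)\le\Gamma_z(H)+\Gamma_z(f)+X$. This gives (2.5).

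Suppose $Y<1/2$. Then $P_z[1_{\mathbb T\setminus U}]>1/2$. Integrating $a^2\le2|H|^2+2B(|H|,a)$ against the Poisson kernel over $\mathbb T\setminus U$ gives $a^2\le4X+4\Gamma_z(H)$. Since $|H|e^{-w1_U}\le|g|\le|H|$ on $\mathbb T$,
$$\Gamma_z(g)\le P_z[|H|^2]-a^2e^{-2Y}\le\Gamma_z(H)+2a^2Y .$$
Again (2.5) follows.

Now integrate (2.5) over $|z|=r$, using
$$\int P(r\tau,\zeta)P(r\tau,\xi)\,d\tau=P(r^2\zeta,\xi)\lesssim\frac{1-r}{(1-r)^2+|\zeta-\xi|^2}.$$
Either operation in (2.1) turns the last expression into $O(|\zeta-\xi|^{-1-\alpha})$. ∎

The next lemma rests on a Sobolev estimate for $|f|/w$ in the new coordinate.

**Lemma 2.** *If $\Phi(Z(f))$ is polar, then there are open sets $G$ of arbitrarily small capacity such that $|f|$ is essentially bounded away from zero on $\mathbb T\setminus\Phi^{-1}(G)$.*

*Proof.* Put $\omega(s)=1+\log^-s$ and $\theta(s)=s/\omega(s)$. We first check that
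$$(\theta(s)-\theta(c))^2\,\omega(s)\,\omega(m)\le8B(s,c),\qquad m=\max(s,c). \tag{2.6}$$
On $(0,m]$ we have $0<\theta'\le2/\omega(m)$. If $s\ge c/2$, then $\omega(s)\le2\omega(m)$, so the left side is at most $8(s-c)^2$. If $s<c/2$, put $L=\log(c/s)>\log2$. The left side is then at most $c^2\omega(s)/\omega(c)\le c^2(1+L)$, while $B(s,c)\ge c^2(2L-1)$. This proves (2.6).

Let $\varphi=\theta(|f|)$, defined in $\mathbb D$ and a.e. on $\mathbb T$. Let $u=\varphi\circ\Phi^{-1}$ on $\mathbb T$. We show that (F2) applies to $u$. We have $\int u^2=\Lambda^{-1}\int|f|^2/w<\infty$. After a change of variables, it remains to prove that
$$\iint\frac{|\varphi(\zeta)-\varphi(\xi)|^2\,w(\zeta)w(\xi)}{|\Phi(\zeta)-\Phi(\xi)|^{1+\alpha}}\,d\zeta\,d\xi<\infty. \tag{2.7}$$
Recall that $|\Phi(\zeta)-\Phi(\xi)|\gtrsim|\zeta-\xi|$.

For $\alpha=1$, apply (2.6) with $s\le c$ the two values of $|f|$. Since $B(s,c)+B(c,s)=2(c^2-s^2)\log(c/s)$, (F4) gives (2.7).

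For $\alpha<1$, put $r_n=1-2^{-n}$ for $n\ge0$, and
$$e_n(\zeta)=\int|\varphi(\zeta)-\varphi(r_n\tau)|^2P(r_n\tau,\zeta)\,d\tau .$$
By (2.6) and (2.3), $\int e_nw\le8\Gamma(f,r_n)$. Consider the pairs with $2^{-n}<|\zeta-\xi|\le2^{1-n}$. If $|\tau-\zeta|\le2^{-n}$, then $P(r_n\tau,\zeta)$ and $P(r_n\tau,\xi)$ are both $\gtrsim2^n$. Averaging the triangle inequality over these $\tau$ gives
$$|\varphi(\zeta)-\varphi(\xi)|^2\lesssim e_n(\zeta)+e_n(\xi).$$
The substitution $\xi'=\Phi(\xi)$ also gives
$$\int_{|\zeta-\xi|>2^{-n}}\frac{w(\xi)\,d\xi}{|\Phi(\zeta)-\Phi(\xi)|^{1+\alpha}}\lesssim2^{n\alpha}.$$
So the integral (2.7) is $\lesssim\sum_n2^{n\alpha}\Gamma(f,r_n)\lesssim D(f)$.

By (F2) there is an open set $G$ of arbitrarily small capacity off which the centred averages of $u$ converge uniformly. We may enlarge $G$ to contain $\Phi(Z(f))$. The limit $\tilde u$ is continuous on the compact set $\mathbb T\setminus G$, and equals $u$ a.e. there.

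Suppose that $\tilde u(\Phi(\zeta))=0$ for some $\Phi(\zeta)\notin G$. Since $u\ge0$, its averages over all shrinking arcs containing $\Phi(\zeta)$ tend to zero. As $\varphi w=|f|$, this says that
$$\int_I|f|=o\Big(\int_Iw\Big)\qquad(\zeta\in I,\ |I|\to0).$$
The kernel $P(r\zeta,\cdot)$ is a positive superposition of indicators of arcs centred at $\zeta$. The arcs longer than any fixed length contribute $o(1)$ as $r\to1$. Fix $0<\varepsilon<1/2$, and put $z=r\zeta$ and $V=P_z[w]\ge1$. It follows that $P_z[|f|]\le\varepsilon V$ for $r$ near $1$.

Hence $|f(z)|\le\varepsilon V$. Since $\log|f|\le|f|+1-w$ on $\mathbb T$, we also have $|f(z)|\le e^{1-V/2}$. Multiplying these bounds gives $|f(z)|^2\le2\varepsilon$. Thus $\zeta\in Z(f)$, a contradiction.

By compactness, $\tilde u\ge\delta$ off $G$ for some $\delta>0$. Therefore $|f|\ge\varphi\ge\delta$ a.e. off $\Phi^{-1}(G)$. ∎

## 3. Analytic cut-off functions

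Fix an integer $N>3/\alpha$, and put $\kappa=1/N$ and $q=2^{-\kappa}$. Dyadic arcs of generation $n\ge0$ have length $2^{-n}$. The parent of $J\ne\mathbb T$ is denoted $\hat J$. Sums over dyadic arcs omit $\mathbb T$.

A *profile* is a function $\psi$ on the dyadic arcs such that
$$\psi(\mathbb T)=1,\qquad q\,\psi(\hat J)\le\psi(J)\le\psi(\hat J).$$
Put $\Delta\psi(J)=\psi(\hat J)-\psi(J)$, and define the energy
$$\mathcal E(\psi)=\sum_J\Delta\psi(J)^2|J|^{1-\alpha}.$$

**Lemma 3.** *For every profile $\psi$ of finite energy there is an outer function $h$ with $|h|\le1$ and $h(0)>0$ such that*
$$D(h)+(\log h(0))^2\lesssim\mathcal E(\psi),\qquad |h(z)|\le\psi(J)\ \text{ whenever }\operatorname{dist}(z,J)\le|J| .$$

*Proof.* Let $\zeta_J$ be the centre of $J$. Put
$$d_J(z)=|J|+|z-\zeta_J|,\qquad k_J(z)=\frac{|J|}{1+|J|-\bar\zeta_Jz},\qquad t_J=\log\frac{\psi(\hat J)}{\psi(J)}\le\frac{\Delta\psi(J)}{\psi(J)},$$
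and define
$$h=\exp\Big(-36\sum_Jt_Jk_J\Big).$$
Since $\psi(J)\ge|J|^\kappa$, the Cauchy–Schwarz inequality gives
$$\sum t_J|J|\le\mathcal E(\psi)^{1/2}\Big(\sum|J|^{1+\alpha-2\kappa}\Big)^{1/2}\lesssim\mathcal E(\psi)^{1/2}.$$
So the series converges locally uniformly, and the bound for $\log h(0)$ holds.

We have $\operatorname{Re}k_J\ge|J|^2/d_J^2>0$. Thus $|h|\le1$, and $h$ is outer by monotone convergence. If $\operatorname{dist}(z,J)\le|J|$, then $d_J(z)\le6|J|$, so $\operatorname{Re}k_J(z)\ge1/36$. The same holds for all ancestors of $J$. Their coefficients telescope, and we obtain $|h(z)|\le\psi(J)$.

It remains to estimate $D(h)$. Given any $z$ and $J$, let $J'\supset J$ be the smallest dyadic arc with $\operatorname{dist}(z,J')\le|J'|$. Minimality gives $|J'|\le2d_J(z)$, so
$$|h(z)|\le\psi(J')\le\psi(J)\big(2d_J(z)/|J|\big)^\kappa .$$
Since $|k_J'|\le2|J|/d_J^2$, it follows that
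$$|h'|\lesssim\sum_J\Delta\psi(J)\,|J|^{1-\kappa}d_J^{\kappa-2}.$$

Put $y=1-|z|$. The arcs of a fixed length $s$ contribute $\lesssim s^\kappa(s+y)^{\kappa-1}$ to $\sum_J|J|^{1+\kappa}d_J^{\kappa-2}$. The whole sum is therefore $\lesssim y^{2\kappa-1}$. By Cauchy–Schwarz,
$$|h'|^2y^{1-\alpha}\lesssim\sum_J\Delta\psi(J)^2|J|^{1-3\kappa}\,y^{2\kappa-\alpha}d_J^{\kappa-2}.$$
The integral of $y^{2\kappa-\alpha}$ over $\{d_J\le R\}$ is $\lesssim R^{2+2\kappa-\alpha}$. Summing over $R=2^j|J|$ and using $3\kappa<\alpha$, we get
$$\int_{\mathbb D}y^{2\kappa-\alpha}d_J^{\kappa-2}\,dA\lesssim|J|^{3\kappa-\alpha}.$$
Hence $D(h)\lesssim\mathcal E(\psi)$. ∎

**Proposition 4.** *Let $G\subset\mathbb T$ be open. There are a set $U$ containing almost all of $\Phi^{-1}(G)$, and an outer function $H$ with $|H|\le1$ and $H(0)>0$, such that*
$$D(H)+(\log H(0))^2+\int_Uw+S(H,U)\lesssim\operatorname{cap}G .$$

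*Proof.* **Step 1: a dyadic potential.** Let $\mu$ be the measure from (F1). Let $3J$ be the union of $J$ and its neighbours of the same generation. Summing over generations shows that
$$\sum_{J:\ \zeta\in J,\ \xi\in3J}|J|^{\alpha-1}\asymp\sum_{J:\ \zeta,\xi\in3J}|J|^{\alpha-1}\asymp K(|\zeta-\xi|).$$
So, for a suitable constant $C_0$, the numbers $a(J)=C_0|J|^{\alpha-1}\mu(3J)$ satisfy
$$\sum_{J\ni\zeta}a(J)\ge2\ \text{ for a.e. }\zeta\in G,\qquad\sum_Ja(J)^2|J|^{1-\alpha}\lesssim\operatorname{cap}G. \tag{3.1}$$

**Step 2: a stopping time.** Put $\sigma(\mathbb T)=1$ and $\sigma(J)=\sigma(\hat J)-a(J)$. Let $\mathcal I$ be the family of maximal dyadic arcs $I\neq\mathbb T$ with $\sigma(I)<q\,\sigma(\hat I)$. If $J$ lies in no member of $\mathcal I$, then $\sigma(J)>0$. By (3.1), $\mathcal I$ therefore covers almost all of $G$. Put
$$U=\Phi^{-1}\Big(\bigcup_{I\in\mathcal I}I\Big).$$

Define a profile $\psi$ as follows.

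- If $J$ lies in no member of $\mathcal I$, put $\psi(J)=\sigma(J)$.
- If $J\subset I\in\mathcal I$ and $J$ shares an endpoint with $I$, put $\psi(J)=q\,\psi(\hat J)$. This includes $J=I$.
- For all other $J\subset I$, put $\psi(J)=\psi(\hat J)$.

The stopping condition says that
$$(1-q)\,\psi(\hat I)<a(I)\qquad(I\in\mathcal I). \tag{3.2}$$
The arcs inside $I$ thus contribute $\lesssim\psi(\hat I)^2|I|^{1-\alpha}\lesssim a(I)^2|I|^{1-\alpha}$ to the energy. On the arcs lying in no member of $\mathcal I$ we have $\Delta\psi=a$. Hence $\mathcal E(\psi)\lesssim\operatorname{cap}G$.

For $I\in\mathcal I$ with ancestors $\mathbb T=J_0\supset\dots\supset J_m=I$, put
$$R(I)=\sum_{n=0}^{m-1}2^{n\alpha}\psi(J_n)^2\ge1.$$
By (3.2), for $n<m$,
$$2^{n\alpha/2}\psi(J_n)\lesssim\sum_{j=n+1}^m2^{-(j-n)\alpha/2}\cdot2^{j\alpha/2}a(J_j).$$
Young's convolution inequality gives $R(I)\lesssim\sum_{J\supset I}a(J)^2|J|^{-\alpha}$. The arcs of $\mathcal I$ are disjoint, so
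$$\sum_{I\in\mathcal I}|I|\,R(I)\lesssim\sum_Ja(J)^2|J|^{1-\alpha}\lesssim\operatorname{cap}G. \tag{3.3}$$
In particular, $\int_Uw=\Lambda\sum|I|\lesssim\operatorname{cap}G$.

**Step 3: pulling back.** For dyadic arcs $L,J$ of the same generation, write $L\sim J$ if $\overline L$ meets $\Phi^{-1}(\overline J)$. Then $L\sim J$ implies $\hat L\sim\hat J$. Since $|\Phi^{-1}(J)|\le\Lambda|J|$, each $J$ is related to at most $\Lambda+2$ arcs $L$. Define
$$\psi^*(\mathbb T)=1,\qquad\psi^*(L)=\psi^*(\hat L)\wedge\min_{J:\,L\sim J}\psi(J).$$
Suppose $\psi^*(L)<\psi^*(\hat L)$. Then $\psi^*(L)=\psi(J)$ for some $J$ with $L\sim J$, and $\psi^*(\hat L)\le\psi(\hat J)$. Hence
$$\psi^*(L)\ge q\,\psi^*(\hat L),\qquad\Delta\psi^*(L)\le\Delta\psi(J).$$
So $\psi^*$ is a profile, and $\mathcal E(\psi^*)\le(\Lambda+2)\mathcal E(\psi)$.

Let $h$ be given by Lemma 3 for $\psi^*$, and put $H=h^N$. Since $|H'|\le N|h'|$, the bounds for $D(H)$ and $\log H(0)$ follow.

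**Step 4: the term $S(H,U)$.** Let $e$ be an endpoint of $I\in\mathcal I$, and put $\zeta_e=\Phi^{-1}(e)$. Continue the chain $J_0\supset\dots\supset J_m=I$ by the dyadic subarcs of $I$ with endpoint $e$. The arc $L_n$ of generation $n$ containing $\zeta_e$ satisfies $L_n\sim J_n$. Therefore
$$|H(\zeta)|\le\psi(J_n)^N\quad\text{for a.e. }\zeta\text{ with }|\zeta-\zeta_e|<2^{-n}.$$
For $n\ge m$ we have $\psi(J_n)^{2N}=\frac14\psi(J_{n-1})^{2N}$. Consequently
$$\int_{\mathbb T}\frac{|H(\zeta)|^2}{|\zeta-\zeta_e|^{1+\alpha}}\,d\zeta\lesssim\sum_{n\ge0}2^{n\alpha}\psi(J_n)^{2N}\lesssim R(I).$$
If $\xi\in\Phi^{-1}(I)$ and $\zeta\notin U$, then $|\zeta-\xi|\ge|\zeta-\zeta_e|$ for one of the two endpoints $e$. Since $\int_{\Phi^{-1}(I)}w=\Lambda|I|$, we conclude that $S(H,U)\lesssim\sum_I|I|R(I)$. Now apply (3.3). ∎

## 4. The cyclicity theorems

**Proof of Theorem A.** Take open sets $G_n$ as in Lemma 2, with $\operatorname{cap}G_n\to0$. Let $U_n,H_n$ be given by Proposition 4. Let $g_n$ be the glued function of Lemma 1, normalized by $g_n(0)>0$. Then
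$$\sup_nD(g_n)<\infty,\qquad|g_n|\le1,\qquad g_n(0)\ge H_n(0)\exp\Big(-\int_{U_n}w\Big)\to1.$$
So $\|g_n-1\|_{H^2}^2\le2-2g_n(0)\to0$, and $g_n\to1$ weakly in $\mathcal D_\alpha$.

On $U_n$ we have $|g_n|\le|f|$. Off $U_n$ we have $|g_n|\le1$, and $|f|$ is essentially bounded away from zero. Thus $|g_n|\le C_n|f|$ a.e. on $\mathbb T$. Since $f$ is outer, the same holds in $\mathbb D$. By (F3), $g_n\in[f]$. Hence $1\in[f]$. ∎

**Proof of Theorem B.** Necessity follows from (F3). If $\log|f|\in L^p$, Hölder's inequality gives (1.1) with $\gamma=1/p$.

Assume (1.1), where we may take $\gamma>0$. Jensen's inequality gives
$$P_z[\log^+|f|]\le\tfrac12\log\big(1+P_z[|f|^2]\big)\lesssim\log\frac2{1-|z|}.$$
Therefore
$$P_z[w]=1+P_z[\log^+|f|]-\log|f(z)|\lesssim(1-|z|)^{-\gamma}.$$
Taking $z$ at distance $|I|$ from the centre of an arc $I$, along the radius, gives $\int_Iw\lesssim|I|^{1-\gamma}$. So $\Phi$ is Hölder continuous and preserves polar sets. Theorem A applies. ∎

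**Proof of Corollary D.** Part (a) follows from Theorem A, because countable sets are polar.

For (b), let $g$ be the outer function whose boundary modulus is the arc distance to $E$. Since $\log|g|\in L^1$, we have $g\in\mathcal D$ by [EKR2, Corollary 4.2]. Theorem 3.1 of [EKR2] states that $[f]$ contains every function of $\mathcal D$ bounded a.e. by the distance to $\underline Z(f)$. So $g\in[f]$; if $\underline Z(f)$ is empty, use (F3) instead. Finally, $Z(g)\subset E$ and $\log|g|\in L^p$, so $g$ is cyclic by Theorem B. ∎

## 5. Proof of Theorem C

The implication (2)⇒(1) is Theorem B when $\alpha=1$. When $\alpha<1$, condition (2) makes $1/f$ bounded, and (F3) applies.

Suppose that (2) fails. Then one of the following holds.

- $\alpha<1$ and $\rho(t)/t\to\infty$ as $t\to0$.
- $\alpha=1$ and $\rho(t)=t^{o(1)}$ along some sequence $t\to0$.

We construct $f$ so that smallness of a multiple $pf$ at one stage of a Cantor construction forces smallness at the preceding stage. Combining a Poincaré inequality with the subharmonicity of the logarithm of the modulus is familiar from uniqueness theorems, starting with [C1]. The exchange between point masses and zero sets appears in [CFG].

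Implied constants in this section depend only on $\alpha$, unless they are marked with the stage $k$.

### A Poincaré inequality

**Lemma 5.** *Let $Q$ run over non-overlapping arcs of length $\delta\le1/4$, with centres $\zeta_Q$. For $0<y\le\delta$ and $h\in\mathcal D_\alpha$,*
$$\sum_Q\frac1\delta\int_Q\big|h-h((1-y)\zeta_Q)\big|^2\lesssim K(y)D(h).$$

*Proof.* Put $s=1-\delta$. We pass from $\zeta\in Q$ to $s\zeta$, then to $s\zeta_Q$, then to $(1-y)\zeta_Q$. For the first two moves, Parseval's identity gives
$$\frac1\delta\int_{\mathbb T}|h(\zeta)-h(s\zeta)|^2\,d\zeta\le\delta^{\alpha-1}D(h),$$
$$\sum_Q\sup_{\zeta\in Q}|h(s\zeta)-h(s\zeta_Q)|^2\lesssim\delta\int_{\mathbb T}|h'(s\zeta)|^2\,d\zeta\lesssim\delta^{\alpha-1}D(h).$$
Note that $\delta^{\alpha-1}\le K(y)$. For the last move, Cauchy–Schwarz gives
$$|h(s\zeta_Q)-h((1-y)\zeta_Q)|^2\lesssim K(y)\int_y^\delta t^{2-\alpha}|h'((1-t)\zeta_Q)|^2\,dt .$$
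For fixed $t\le\delta$, the discs of radius $t/2$ about the points $(1-t)\zeta_Q$ are disjoint. The mean value inequality gives
$$\sum_Q|h'((1-t)\zeta_Q)|^2\lesssim t^{-2}\int_{t/2<1-|z|<3t/2}|h'|^2\,dA .$$
Integrating against $t^{2-\alpha}dt$ completes the proof. ∎

### The building block

Let $0<r<1/4$. For $\operatorname{Re}W>0$ define
$$m=r,\quad b(W)=\frac W{W+r}\qquad(\alpha<1),$$
$$m=r^5,\quad b(W)=\frac1{\log(1/r)}\int_{r^2}^r\frac W{W+t}\,\frac{dt}t\qquad(\alpha=1).$$
In both cases $|b|\le1$ and $\operatorname{Re}b\ge|W|^2/(|W|+r)^2$. For $0<\ell<m$, put
$$u(z)=b(W)^2e^{-m/W},\qquad W=1+\ell-z .$$
This function is analytic and zero-free near $\overline{\mathbb D}$. On $\overline{\mathbb D}$ it satisfies
$$0\le\log\frac1{|u|}\le\frac{5r}{|W|},\qquad|u(z)|\le e^{-m/(36\ell)}\ \text{ if }|1-z|\le5\ell, \tag{5.1}$$
$$|u'|\lesssim\frac r{|W|^2},\qquad D(u)\lesssim\frac1{K(m)}. \tag{5.2}$$
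The bounds (5.1) follow from those on $b$ and from $\operatorname{Re}(1/W)\ge\ell/|W|^2$.

For $\alpha<1$, (5.2) follows from $|u'|\le3r/|W+r|^2$. For $\alpha=1$ we have $|b|\le|W|/r^2$, so $|u'|\le2|b'|+r$, where
$$b'(W)=\frac{r-r^2}{\log(1/r)\,(W+r^2)(W+r)}.$$
This gives (5.2), since $\int_{\mathbb D}|b'(W)|^2dA\lesssim1/\log(1/r)$.

### The induction

At stage $k$ we have:

- a union $E_k$ of $M_k$ disjoint closed arcs of length $\ell_k$;
- a number $0<\eta_k\le16^{-k}$;
- a function $F_k$, analytic and zero-free near $\overline{\mathbb D}$, with $|F_k|\le1$ on $\overline{\mathbb D}$ and
$$|F_k(z)|\le\eta_k^2\quad\text{if }z\in\overline{\mathbb D}\text{ and }\operatorname{dist}(z,E_k)\le\ell_k. \tag{5.3}$$

Start with one arc of length $1/4$, with $\eta_1=1/16$ and $F_1=\eta_1^2$.

Given stage $k$, take parameters $r,\ell$, to be chosen below. Put
$$A=3600\log(2/\eta_k),\qquad y=m/A .$$
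Let $M$ be the least multiple of $M_k$ with
$$M\ge4^k\eta_k^{-2}K(y). \tag{5.4}$$
Divide $E_k$ into $M$ arcs $Q$ of equal length $\delta$, called *cells*. Let $E_{k+1}$ consist of the closed arcs of length $\ell$ concentric with the cells. Put $M_{k+1}=M$, $\ell_{k+1}=\ell$, and
$$\eta_{k+1}=e^{-m/(72\ell)},\qquad\Pi_k(z)=\prod_Qu(\bar\zeta_Qz),\qquad F_{k+1}=F_k\Pi_k .$$
By (5.1), condition (5.3) holds at stage $k+1$.

The parameters are chosen as follows.

- If $\alpha<1$, fix a large $R$, put $r=R\ell$, and let $\ell\to0$.
- If $\alpha=1$, put $r=\rho(\ell)^2$, and let $\ell\to0$ along a sequence on which $\rho(\ell)=\ell^{o(1)}$.

In both cases $r\to0$ and $M\asymp_k1/\delta\asymp_kK(r)$. We claim that the following hold once $R$ is large enough and then $\ell$ is small enough.

**(i)** $\ell\le y<\delta$, $\ \eta_{k+1}\le16^{-k-1}$, $\ M/K(\ell)\le1/k$, and $Mr\le2^{-k}$.

**(ii)** $\log(1/|\Pi_k(z)|)\le2^{-k}\rho(t)/t$, where $t=1-|z|$.

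**(iii)** $\|F_k\Pi_k'\|_*\lesssim2^{-k}$, where $\|\cdot\|_*$ is the norm of $L^2((1-|z|)^{1-\alpha}dA)$.

*Proof of (i).* If $\alpha<1$, then $m/\ell=R$ and $K(r)/K(\ell)=R^{\alpha-1}$. If $\alpha=1$, then $m/\ell\to\infty$ and $K(r)/K(\ell)\to0$. In both cases $rK(r)\to0$. These facts give (i).

*Proof of (ii).* For $j\ge2$, the $j$-th nearest centre to $z$ is at distance $\gtrsim j\delta$. So (5.1) gives, for small $\ell$,
$$\log\frac1{|\Pi_k(z)|}\lesssim\frac r\ell+\frac r\delta\log(2M)\lesssim\frac r\ell .$$
It also gives the bound $5Mr/t$. Since $\rho$ is increasing and concave,
$$t\log\frac1{|\Pi_k(z)|}\lesssim Mr\min\Big(1,\frac t{M\ell}\Big)\le\frac{Mr}{\rho(M\ell)}\,\rho(t).$$
If $\alpha<1$, then $M\ell\to0$, and $Mr/\rho(M\ell)=R\,M\ell/\rho(M\ell)\to0$. If $\alpha=1$, then $Mr/\rho(M\ell)\le Mr^{1/2}\to0$. This proves (ii).

*Proof of (iii).* The discs $\{|z-\zeta_Q|<\delta\}$ are disjoint, and $|F_k|\le\eta_k^2$ on their intersections with $\mathbb D$. By (5.2),
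$$|F_k\Pi_k'|\le\eta_k^2\sum_Q1_{\{|z-\zeta_Q|<\delta\}}|u'(\bar\zeta_Qz)|+C\sum_Q\frac r{(\delta+|z-\zeta_Q|)^2}.$$
Since $K(y)\le AK(m)$, for small $\ell$ the first term has squared norm
$$\lesssim\eta_k^4M/K(m)\lesssim4^k\eta_k^2A\lesssim4^{-k}.$$
The second term is $\lesssim r/(\delta(\delta+1-|z|))$, so its squared norm is $\lesssim r^2\delta^{-2-\alpha}$. This is $\asymp_kr^2K(r)^{2+\alpha}$, which tends to zero. This proves (iii).

Fix parameters satisfying (i)–(iii) at each stage. By (5.1) and (i),
$$\log\frac1{|\Pi_k(z)|}\le\frac{5\cdot2^{-k}}{\operatorname{dist}(z,E_k)}. \tag{5.5}$$
Also $\Pi_k(0)>0$. By monotone convergence, $F_k$ tends locally uniformly to an outer function $f$. By (iii), $\|F_{k+1}'\|_*\le\|F_k'\|_*+C2^{-k}$, so $f\in\mathcal D_\alpha$. By (ii), $f$ satisfies (1.2).

The set $E=\bigcap E_k$ is polar by (i) and (F1). By (5.3), $f$ tends to zero at each point of $E$. Near any other point of $\mathbb T$, $|f|$ is bounded away from zero by (5.5). There $f'$ is bounded as well, because $|\Pi_k'|\lesssim2^{-k}\operatorname{dist}(z,E_k)^{-2}$. So $f$ is continuous on $\overline{\mathbb D}$ and $Z(f)=E$.

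### The function $f$ is not cyclic

Let $p\ne0$ be a polynomial, and let $h=(pf)\wedge1$. Put
$$x_k=\frac{|\{\zeta\in E_k:|h(\zeta)|>\eta_k\}|}{|E_k|}.$$
By (5.3), $x_k=0$ for all large $k$.

Fix $k$, and use the notation of that step of the induction. Call a cell $Q$ *good* if $|h|\le\eta_{k+1}$ on at least half of its central arc $Q\cap E_{k+1}$. The proportion of cells that are not good is at most $2x_{k+1}$.

Put $z_Q=(1-y)\zeta_Q$. Since $\ell\le y$, we have $P(z_Q,\cdot)\ge1/(25y)$ on the central arc. As $|h|\le1$, every good cell satisfies
$$\log|h(z_Q)|\le-\frac\ell2\cdot\frac1{25y}\cdot\frac m{72\ell}=-\frac A{3600}=\log\frac{\eta_k}2 .$$
So, on a good cell, $|h|>\eta_k$ implies $|h-h(z_Q)|>\eta_k/2$. Chebyshev's inequality, Lemma 5 and (5.4) give
$$x_k\le2x_{k+1}+\frac{CK(y)}{M\eta_k^2}D(h)\le2x_{k+1}+C4^{-k}D(h).$$
Iterating and using (2.4), we obtain
$$\frac{|\{\zeta\in E_1:|p(\zeta)f(\zeta)|>1/16\}|}{|E_1|}=x_1\lesssim D(pf),$$
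with a constant independent of $p$. If $p_nf\to1$ in $\mathcal D_\alpha$, the left side would tend to $1$ and the right side to $0$. Hence $f$ is not cyclic. ∎

## 6. Proof of Corollary E

By [CT, Theorems 1.1 and 2.2], $\sigma(T)=\operatorname{supp}\mathfrak a$ and $\mathfrak a=[f]\cap\operatorname{Mult}(\mathcal D_\alpha)$. Since $f$ has no zeros in $\mathbb D$, the support lies in $\mathbb T$ [CT, Section 3].

Suppose $\lambda\in\mathbb T\setminus\operatorname{supp}\mathfrak a$. Then $[f]$ contains a function $1-(z-\lambda)\phi$ with $\phi$ bounded. This function is bounded away from zero near $\lambda$. By (F3), $\lambda\notin Z(f)^\sharp$. This proves the first inclusion.

For the second, let $V\ni\lambda$ be an open arc, with distinct endpoints $\zeta_1,\zeta_2$, such that $\Phi_f(Z(f)\cap V)$ is polar. We must show that $\lambda\notin\operatorname{supp}\mathfrak a$. Scaling $f$ changes $w_f$ by a bounded factor, so we may assume $|f|\le1$.

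Let $p=(z-\zeta_1)(z-\zeta_2)$. For $X=V$ or $X=\mathbb T\setminus V$, let $f_X$ be the outer function with modulus $|f|$ on $X$ and $1$ elsewhere. We use Korenblum's estimate
$$|p^2f_X'|\lesssim1+|f'|. \tag{6.1}$$
To prove it, suppose first that $z/|z|\notin X$. Then $\operatorname{dist}(z,X)\ge|p(z)|/2$, so
$$|f_X'/f_X|\lesssim|p|^{-2},\qquad\log(1/|f_X|)\lesssim(1-|z|)\,|p|^{-2}.$$
The first bound gives (6.1). If $z/|z|\in X$, both bounds hold for $f_{\mathbb T\setminus X}$. When $|p|^2\ge1-|z|$, they give (6.1) on differentiating $f_X=cf/f_{\mathbb T\setminus X}$, where $|c|=1$. When $|p|^2<1-|z|$, use $|f_X'|\le(1-|z|)^{-1}$.

Since $f$ is a multiplier, so is every bounded analytic $\phi$ with $|\phi'|\lesssim1+|f'|$. Thus $\phi_1=p^2f_V$ and $\phi_2=p^2f_{\mathbb T\setminus V}$ are multipliers, and $\phi_1\phi_2\in[f]$.

The function $\phi_1$ is outer, and $Z(\phi_1)\subset(Z(f)\cap V)\cup\{\zeta_1,\zeta_2\}$. On each compact subarc of $V$ the ratio $w_{\phi_1}/w_f$ is bounded. So $\Phi_{\phi_1}\circ\Phi_f^{-1}$ is locally Lipschitz on $\Phi_f(V)$, and $\Phi_{\phi_1}(Z(\phi_1))$ is polar. By Theorem A, $\phi_1$ is cyclic. It follows that $\phi_2\in[f]$, and hence $\phi_2\in\mathfrak a$.

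Finally, $\phi_2$ is analytic and nonzero at $\lambda$. The function $(\phi_2-\phi_2(\lambda))/(z-\lambda)$ is a multiplier by the same derivative test. Therefore $\lambda\notin\operatorname{supp}\mathfrak a$.

If $\alpha=1$ and (1.1) holds, then $\Phi_f$ and $\Phi_f^{-1}$ both preserve polar sets, so the two bounds for $\sigma(T)$ agree. ∎
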